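\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\OO}{\mathbb O}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cC}{\mathcal C}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}

\title[Real forms of least volume]
{Real forms of least volume in Hermitian symmetric spaces and complex flag manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the orientable real forms of Hermitian symmetric spaces of compact type
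which have the least volume among the Lagrangian cycles in their homology class.
They are the real forms without $\Z_2$-homology in odd degrees.
In particular, Oh's conjecture on Hamiltonian volume minimization holds
for all quaternionic Grassmann manifolds and for the Cayley projective plane,
and the minimizers are unique up to congruence.
We also prove that every product of real forms of rank one is Hamiltonian volume minimizing,
and that so is every quaternionic flag manifold
for an open cone of invariant K\"ahler metrics on the ambient complex flag manifold.
\end{abstract}

\maketitle

\section{Introduction}

In 1990, Oh \cite{Oh90} began to study the volume of Lagrangian submanifolds
under Hamiltonian deformations.
A closed Lagrangian submanifold $L$ of a K\"ahler manifold $M$ is
{\it Hamiltonian volume minimizing} if $\vol(\phi L)\geq\vol(L)$
for every Hamiltonian diffeomorphism $\phi$ of $M$.
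The natural candidates are the {\it real forms},
that is, the components of the fixed point sets of anti-holomorphic involutive isometries.
Oh conjectured that such a fixed point set in a K\"ahler--Einstein manifold
is Hamiltonian volume minimizing
if it is a compact Einstein manifold of positive Ricci curvature (see also \cite{IOS}).

In Hermitian symmetric spaces of compact type the following positive results are known.
Kleiner and Oh \cite{Oh90} treated $\R P^n\subset\C P^n$.
Iriyeh, Ono and Sakai \cite{IOS} treated $S^1\times S^1\subset S^2\times S^2$.
The sphere $S^n$ in the hyperquadric $Q_n(\C)$ was treated
by Gluck, Morgan and Ziller \cite{GMZ} for even $n$,
and by Iriyeh, Sakai and Tasaki \cite{IST}, using an inequality of L\^e \cite{Le}, for all $n$.
Finally, the diagonal in $M_1\times\overline{M_1}$ and $\HH P^n\subset G_2(\C^{2n+2})$
are homologically volume minimizing,
by Wirtinger's inequality and its quaternionic analogue \cite{Berger,Tasaki}.
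When $M$ is irreducible, all these real forms have rank one.

The method of Kleiner and Oh has three ingredients.
Two of them are now available in great generality.
One is the Arnold--Givental inequality $\#(L\cap\phi L)\geq SB(L;\Z_2)$ \cite{Oh95,BSWX},
where $SB(L;\Z_2)=\dim H_*(L;\Z_2)$.
The other is global tightness, which says that equality holds when $\phi$ is an isometry.
It is due to Tanaka and Tasaki \cite{TT1} for Hermitian symmetric spaces,
and to Ikawa, Iriyeh, Okuda, Sakai and Tasaki \cite{IIOST} for complex flag manifolds.
The third ingredient is a sharp inequality on the Grassmann manifold of Lagrangian subspaces
of a tangent space.
This is the difficult one,
because the orbits of the isotropy group there have large codimension in general.

In this paper we prove such inequalities.
By a {\it Lagrangian cycle} we mean a Lagrangian immersion of a closed oriented manifold,
which need not be connected.
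The problem of minimizing the volume among homologous Lagrangian cycles
was studied by Schoen and Wolfson \cite{SW}.
Our main theorem determines the real forms which solve it.

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:1-1}
Let $L$ be an orientable real form of a Hermitian symmetric space $M$ of compact type.
Then $L$ has the least volume among the Lagrangian cycles in its real homology class
if and only if
$$
\chi(L)=SB(L;\Z_2).
$$
If this holds and $M$ is irreducible,
then every Lagrangian cycle of least volume in this class is congruent to $L$.
\end{theorem}

The condition $\chi(L)=SB(L;\Z_2)$ itself implies that $L$ is orientable.
Since $\phi L$ is homologous to $L$, we obtain Oh's conjecture
for a family of real forms of arbitrary rank and for an exceptional one.

\begin{corollary}\label{cor:1-2}
The real forms
$$
G_p(\HH^{p+q})\subset G_{2p}(\C^{2p+2q})\quad(p,q\geq1),\qquad
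\OO P^2\subset E_6/T\cdot Spin(10)
$$
are Hamiltonian volume minimizing,
and $\vol(\phi L)=\vol(L)$ holds only if $\phi L$ is congruent to $L$.
Arbitrary products of them are also Hamiltonian volume minimizing.
\end{corollary}

The next theorem also covers real forms which are non-orientable or homologous to zero.
It contains the volume minimizing theorems of \cite{Oh90}, \cite{IOS} and \cite{IST}.

\begin{theorem}[Theorem \ref{thm:rank one}]\label{thm:1-3}
Every product of real forms of rank one, that is, of copies of
$\R P^n$, $S^n$, $\C P^n$, $\HH P^n$ and $\OO P^2$ with arbitrary dimensions and scales,
is Hamiltonian volume minimizing
in the product of the corresponding Hermitian symmetric spaces.
\end{theorem}

Our method is not restricted to symmetric spaces.
Consider the real flag manifold $F_{n_1,\ldots,n_r}(\HH^n)$
in the complex flag manifold $F_{2n_1,\ldots,2n_r}(\C^{2n})$ (see \cite[Section 5.1]{IIOST}).
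The invariant K\"ahler metrics of the latter are parametrized
by positive numbers $\lambda_1,\ldots,\lambda_r$,
the gaps between consecutive eigenvalues of the base point of the adjoint orbit.

\begin{theorem}[Theorem \ref{thm:flag}]\label{thm:1-4}
For any $n,n_1,\ldots,n_r$ there is $\varepsilon>0$ with the following property.
If $\lambda_{a+1}\leq\varepsilon\lambda_a$ for $1\leq a<r$,
then $F_{n_1,\ldots,n_r}(\HH^n)$ has the least volume
among the Lagrangian cycles in its real homology class.
If $r=2$ and $n_1=1$, this holds for every invariant K\"ahler metric.
\end{theorem}

We do not decide Oh's conjecture for all real forms.
By Takeuchi \cite{Takeuchi}, the real forms of irreducible Hermitian symmetric spaces
which are stable minimal submanifolds are $S^n$, $G_p(\HH^{p+q})$, $\OO P^2$ and $Sp(m)$.
Among them only $Sp(m)$ with $m\geq2$ is left open.
We also leave open the real Grassmann manifolds of higher rank,
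and the question whether the real forms in Corollary \ref{cor:1-2}
minimize the volume among non-Lagrangian cycles as well.

In Section \ref{sec:real forms} we recall the classification of real forms
and describe their tangent spaces.
In Section \ref{sec:calibrations} we study closed forms
which satisfy the inequality of a calibration \cite{HL} on Lagrangian subspaces only.
An inequality of this type was used by Anciaux \cite{Anciaux} in indefinite complex space.
A product of calibrations need not be a calibration \cite{Zust},
and we prove two lemmas to deal with products.
In Section \ref{sec:volume} we prove the theorems,
and in Section \ref{sec:examples} we work out two examples.

For $G_p(\HH^{p+q})$ we use a power of a top Chern form.
The closest earlier ideas are the use of powers of Euler forms in \cite{GMZ},
the integral geometry of sub-Grassmannians in \cite{Le},
and Goldstein's comparison \cite{Goldstein} of isotropic submanifolds of $\C P^n$
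with complex subspaces.
Theorems \ref{thm:1-1} and \ref{thm:1-4} do not use Floer theory.

\section{Real forms and their tangent spaces}\label{sec:real forms}

In this section we fix the notation,
and show that certain real forms are characterized by their tangent spaces.

Let $M=G/K$ be a Hermitian symmetric space of compact type and of complex dimension $N$.
Here $G$ is the identity component of the isometry group,
and the metrics of the irreducible factors may have arbitrary scales.
Two submanifolds are {\it congruent} if an element of $G$ maps one to the other.
A real form $L$ of $M$ is totally geodesic,
is the whole fixed point set of its involution, and is an orbit of a connected subgroup of $G$.
By \cite{TT2}, it is a product of diagonals $M_1\subset M_1\times\overline{M_1}$
and of real forms of irreducible spaces.
The latter were classified by Leung \cite{Leung} and Takeuchi \cite{Takeuchi}:
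$$
\begin{array}{c|l}
M & \text{real forms}\\ \hline
G_p(\C^{p+q}) & G_p(\R^{p+q}),\quad G_{p/2}(\HH^{(p+q)/2})\ (p,q\text{ even}),\quad U(p)\ (p=q)\\
SO(2m)/U(m),\ m\geq5 & SO(m),\quad U(m)/Sp(m/2)\ (m\text{ even})\\
Sp(m)/U(m) & U(m)/O(m),\quad Sp(m/2)\ (m\text{ even})\\
Q_n(\C),\ n\geq3 & S^{k,n-k}=(S^k\times S^{n-k})/\Z_2\quad(S^{0,n}=S^n)\\
E_6/T\cdot Spin(10) & \OO P^2,\quad G_2(\HH^4)/\Z_2\\
E_7/T\cdot E_6 & T\cdot(E_6/F_4),\quad (SU(8)/Sp(4))/\Z_2
\end{array}
$$

We call $L$ {\it even} if $\chi(L)=SB(L;\Z_2)$,
that is, if $H_k(L;\Z_2)=0$ for all odd $k$.
By the table and the K\"unneth formula, $L$ is even if and only if
each of its factors is a diagonal or one of
\begin{equation}\label{eq:even}
G_p(\HH^{p+q}),\qquad S^{2m},\qquad \OO P^2.
\end{equation}
The other entries of the table which are orientable and satisfy $\chi\neq0$ are
\begin{equation}\label{eq:not even}
G_{2p}(\R^{2p+2q}),\qquad S^{2k,2m-2k}\ (0<k<m),\qquad G_2(\HH^4)/\Z_2.
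\end{equation}
Corresponding members of (\ref{eq:even}) and (\ref{eq:not even}) lie in the same $M$.
They have the same Euler number, namely $\binom{p+q}{p}$, $2$ and $3$ respectively.

Suppose that $L$ contains the origin $o$, and put $E=T_oM$ and $W=T_oL$.
We identify $(E,W)$ with $(\C^N,\R^N)$,
and write $J$ for the multiplication by $\sqrt{-1}$.
Then $K$ is a connected subgroup of $U(N)$ which contains the unit scalars
and is stable under complex conjugation.
Hence
\begin{equation}\label{eq:Cartan}
\mathfrak k=\mathfrak k_0\oplus\sqrt{-1}\cJ,\qquad K=\exp(\sqrt{-1}\cJ)K_0,
\end{equation}
where $\cJ$ is a space of real symmetric matrices containing $1$,
and $K_0\subset SO(N)$ is the connected subgroup with Lie algebra $\mathfrak k_0$.

For $L=G_p(\HH^{p+q})$ we have $E=\Hom_\C(\C^{2p},\C^{2q})$
and $W=\Hom_\HH(\HH^p,\HH^q)$, and $K$ is the image of $U(2p)\times U(2q)$.
The space $\cJ$ consists of the maps $w\mapsto Aw+wB$,
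where $A$ and $B$ are quaternionic Hermitian matrices.

The real forms of rank one are as follows.
$$
\begin{array}{c|c|c|c}
L & M & \cJ & \cJ^\C\\ \hline
\R P^n & \C P^n & \mathrm{Sym}_n(\R) & S^2\C^n\\
\C P^n & \C P^n\times\overline{\C P^n} & \mathrm{Herm}_n(\C) & \C^n\otimes\C^n\\
\HH P^n & G_2(\C^{2n+2}) & \mathrm{Herm}_n(\HH) & \Lambda^2\C^{2n}\\
S^n & Q_n(\C) & \R1 & \C\\
\OO P^2 & E_6/T\cdot Spin(10) & \R1\oplus\{\Gamma_u\mid u\in\R^9\} & \C^{10}
\end{array}
$$
Here $\Gamma_u$ is the Clifford multiplication on $\R^{16}$, with $\Gamma_u^2=|u|^2$.
In each of these five cases $\cJ$ is closed under $(X,Y)\mapsto XY+YX$.
Therefore $K$ acts on $\cJ^\C$ by $k\cdot S=kS\,{}^tk$.
This representation is given in the last column, and it is irreducible.

\begin{lemma}\label{lem:rigid}
Let $L$ be one of the real forms {\rm(\ref{eq:even})}.
Let $L'$ be a closed connected immersed submanifold of $M$
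whose tangent spaces all belong to the $G$-orbit of $W$.
Then $L'$ is a covering of $gL$ for some $g\in G$.
\end{lemma}

\begin{proof}
It is enough to show that the second fundamental form $h$ of $L'$ vanishes at a given point.
We may assume that this point is $o$ and that the tangent space there is $W$.
Since $L'$ is Lagrangian, $C(u,v,w)=\langle h(u,v),Jw\rangle$ is a symmetric trilinear form on $W$.
Parallel translations of $M$ are induced by elements of $G$.
Thus, if we translate the tangent spaces of $L'$ back to $o$ along a curve in $L'$ with velocity $u$,
we obtain a curve in the orbit $KW$ with velocity $h(u,\cdot)$.
By (\ref{eq:Cartan}), the bilinear form $C(u,\cdot,\cdot)$ belongs to $\cJ$.

Let $L$ be $S^{2m}$ or $\OO P^2$.
Each unit vector $w$ lies in a subspace of dimension at least two
on which all the forms in $\cJ$ are multiples of the inner product.
For $S^{2m}$ this subspace is $W$.
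For $\OO P^2$ it is the $(+1)$-eigenspace of some $\Gamma_u$ with $|u|=1$;
these eigenspaces cover $W$ because $Spin(9)$ is transitive on $S^{15}$.
For a unit vector $w'\perp w$ in this subspace, we get
$C(w,w,w)=C(w,w',w')=C(w',w,w')=0$.
Hence $C=0$.

Let $L=G_p(\HH^{p+q})$.
Take unit vectors $a\in\HH^q$ and $b\in\HH^p$, and put $w_0=ab^*$.
On the subspace $W'=\{a'b^*\mid a'\in\HH^q\}$ all the forms in $\cJ$ are invariant under
the complex structure $I(a'b^*)=a'ib^*$. Hence on $W'$
$$
C(Iu,v,w)=-C(u,Iv,w)=C(u,v,Iw)=-C(Iu,v,w),
$$
so $C$ vanishes on $W'$.
Likewise $C$ vanishes on $W''=\{a(b')^*\mid b'\in\HH^p\}$.
Since $\cJ w_0\subset W'+W''$, we also have $C(w_0,w_0,u)=0$ for $u\perp W'+W''$.
Thus $C(u,w_0,w_0)=0$ for all $u\in W$.
If $C(u,\cdot,\cdot)$ is given by $(A,B)$,
this says that $a^*Aa+b^*Bb=0$ for all unit vectors $a$ and $b$.
Then $A$ and $B$ are opposite real scalars, and $C(u,\cdot,\cdot)=0$.
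\end{proof}

\section{Lagrangian calibrations}\label{sec:calibrations}

In this section we define Lagrangian calibrations and prepare two lemmas on their products.

Let $E$ be a Hermitian vector space of complex dimension $N$.
A real subspace is {\it isotropic} if the K\"ahler form vanishes on it.
For a $k$-form $\beta$ and a real $k$-dimensional subspace $V$,
we write $\beta(V)$ for the value of $\beta$ on an orthonormal basis of $V$.
It is defined up to sign if $V$ is not oriented.
For an $N$-form $\beta$ we set
$$
\|\beta\|=\max\{|\beta(V)|\mid V\subset E\text{ is Lagrangian}\}.
$$

\begin{definition}
A closed form $\psi$ of middle degree on a K\"ahler manifold is a {\it Lagrangian calibration}
if $\|\psi_x\|\leq1$ at every point $x$.
It {\it calibrates} a closed connected Lagrangian submanifold $L$
if $|\psi(T_xL)|=1$ for all $x\in L$.
\end{definition}

In this case $\psi$ orients $L$, and a Lagrangian cycle $L'$ homologous to $L$ over $\R$ satisfies
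\begin{equation}\label{eq:Stokes}
\vol(L)=\int_L\psi=\int_{L'}\psi\leq\vol(L').
\end{equation}
Invariant forms on a symmetric space are closed.
So, in order to calibrate a real form of $G/K$, it suffices to find
a $K$-invariant $N$-form $\psi$ on $E=T_oM$ with $\|\psi\|\leq1$ and $|\psi(W)|=1$.

For a linear map $A$ from a Euclidean space $V$ to $\R^k$, put $\Jac(A)=\det(A\,{}^tA)^{1/2}$.
If $\alpha$ is the pull-back of the volume form of $\R^k$ by $A$,
and $\beta$ has degree $\dim V-k$, then
\begin{equation}\label{eq:Jac}
|(\alpha\wedge\beta)(V)|=\Jac(A)\,|\beta(\ker A)|.
\end{equation}
The right-hand side is read as $0$ when $A$ is not surjective.

For an oriented subspace $T\subset E$,
let $\nu_T$ be the pull-back of the volume form of $T$ by the orthogonal projection.
For forms $\beta_i$ on $E_i$, we denote by $\beta_1\times\beta_2$
the exterior product of their pull-backs to $E_1\oplus E_2$.
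The $k$-fold product of $\beta$ is written $\beta^{\times k}$.
To a Lagrangian subspace $V=u\R^N$ of $\C^N$, where $u\in U(N)$,
we attach the symmetric unitary matrix $S_V=u\,{}^tu$.
The reflection in $V$ is $x\mapsto S_V\bar x$.

The first lemma is a metric version of linear symplectic reduction.

\begin{lemma}\label{lem:reduction}
Let $V\subset\C^{N_1}\oplus\C^{N_2}$ and $T\subset\C^{N_2}$ be Lagrangian subspaces,
and write $S_V=(S_{ij})_{i,j=1,2}$ in blocks.
Then there is a Lagrangian subspace $V_T\subset\C^{N_1}$ such that
$$
|(\beta\times\nu_T)(V)|=2^{-N_2}\,|\det(1+\bar S_TS_{22})|\;|\beta(V_T)|
$$
for every $N_1$-form $\beta$ on $\C^{N_1}$.
\end{lemma}

\begin{proof}
Apply (\ref{eq:Jac}) to the projection $V\to T$.
Its kernel is $V\cap(\C^{N_1}\oplus T^\perp)$.
The image of this kernel in $\C^{N_1}$ is isotropic, because $V$ and $T^\perp$ are.
Hence $|(\beta\times\nu_T)(V)|=c\,|\beta(V_T)|$ for all complex-valued $\beta$,
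with a Lagrangian subspace $V_T$ and a constant $c\geq0$.
If the projection is not surjective or the image has dimension less than $N_1$,
then $c=0$ and $V_T$ is arbitrary.

To find $c$, let $\beta$ be the complex determinant,
which has modulus one on every Lagrangian subspace.
Up to a constant of modulus one,
$\beta\times\nu_T$ is then the pull-back of the complex determinant of $\C^{N_1+N_2}$ by
$$
(x_1,x_2)\longmapsto\big(x_1,\tfrac12(x_2+S_T\bar x_2)\big).
$$
On $V$ we have $\bar x_2=\bar S_{21}x_1+\bar S_{22}x_2$.
So this map agrees on $V$ with a block triangular complex linear map
of determinant $2^{-N_2}\det(1+S_T\bar S_{22})$.
The modulus of this determinant is $c$.
\end{proof}

Next, let $V\subset E_1\oplus E_2$ be Lagrangian, where $\dim_\C E_i=N_i$.
Diagonalizing the squared length of the $E_1$-component on $V$,
we obtain an orthonormal basis
\begin{equation}\label{eq:basis}
v_j=c_ja_j+s_jb_j,\qquad c_j,s_j\geq0,\quad c_j^2+s_j^2=1
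\end{equation}
of $V$. The $a_j$ with $c_j>0$ are orthonormal in $E_1$,
and the $b_j$ with $s_j>0$ are orthonormal in $E_2$.
Let $P$ be the compression to $E_1$ of the orthogonal projection onto $V$,
that is, $P=\sum_jc_j^2\langle\,\cdot\,,a_j\rangle a_j$.
From $JV=V^\perp$ we get
\begin{equation}\label{eq:JP}
JP=(1-P)J.
\end{equation}
We put
$$
\delta(V,E_1)=\tr P(1-P)=\sum_jc_j^2s_j^2 .
$$
This number vanishes exactly when $V=(V\cap E_1)\oplus(V\cap E_2)$.

We call a real $N$-form $\beta$ on $E$ {\it self-dual} if there is an anti-unitary map $\iota$ of $E$
such that $\iota^*\beta=\pm{*\beta}$, where $*$ is the Hodge operator.
Products of self-dual forms are self-dual.

\begin{lemma}\label{lem:doubling}
Let $\beta_i$ be a self-dual $N_i$-form on $E_i$ for $i=1,2$,
and let $V\subset E_1\oplus E_2$ be Lagrangian.
Then there are Lagrangian subspaces $V_i\subset E_i\oplus E_i$
with $\delta(V_i,E_i\oplus0)=\delta(V,E_i)$ such that
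$$
|(\beta_1\times\beta_2)(V)|^2\leq|(\beta_1\times\beta_1)(V_1)|\;|(\beta_2\times\beta_2)(V_2)|.
$$
\end{lemma}

\begin{proof}
We use the basis (\ref{eq:basis}).
For a set $I$ of indices, let $I'$ be its complement,
and put $w_I=\prod_{j\in I}c_j\prod_{j\in I'}s_j\geq0$. Then
$$
(\beta_1\times\beta_2)(V)=\sum_{\#I=N_1}\pm w_I\,\beta_1(a_I)\beta_2(b_{I'}).
$$
By the Cauchy--Schwarz inequality its square is at most $\Sigma_1\Sigma_2$, where
$\Sigma_1=\sum w_I\beta_1(a_I)^2$ and $\Sigma_2=\sum w_I\beta_2(b_{I'})^2$.
By symmetry it suffices to treat $\Sigma_1$.

Deleting or adding indices with $(c_j,s_j)=(0,1)$ changes neither $\Sigma_1$ nor $P$.
So we may suppose that $a_1,\ldots,a_{2N_1}$ is an orthonormal basis of $E_1$. Put
$$
V_1=\{(P^{1/2}x,\ \iota(1-P)^{1/2}x)\mid x\in E_1\}.
$$
By (\ref{eq:JP}) we have $P^{1/2}JP^{1/2}=(1-P)^{1/2}J(1-P)^{1/2}$.
Since $\iota$ reverses the K\"ahler form, $V_1$ is Lagrangian.
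It has the orthonormal basis $(c_ja_j,s_j\iota a_j)$, which gives the claim on $\delta$.
Moreover, up to signs independent of $I$,
$$
(\beta_1\times\beta_1)(V_1)
=\pm\sum_I\mathrm{sgn}(I,I')\,w_I\,\beta_1(a_I)\,(*\beta_1)(a_{I'})=\pm\Sigma_1 .
$$
This proves the lemma.
\end{proof}

\begin{corollary}\label{cor:doubling}
Let $\beta_1,\ldots,\beta_r$ be self-dual, and suppose that $\|\beta_i^{\times k}\|\leq1$ for all $i$ and $k$.
Then $\|\beta_1^{\times k_1}\times\cdots\times\beta_r^{\times k_r}\|\leq1$ for all $k_1,\ldots,k_r$.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:doubling}, the square of this number is at most
$$
\|\beta_1^{\times2k_1}\|\;\|\beta_2^{\times2k_2}\times\cdots\times\beta_r^{\times2k_r}\|.
$$
The claim follows by induction on $r$.
\end{proof}

\section{The volume of real forms}\label{sec:volume}

In this section we prove the theorems stated in the introduction.
We treat the quaternionic Grassmann manifolds and the real forms of rank one separately.
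Then we combine the two cases, and finally we pass to flag manifolds.

\subsection{Quaternionic Grassmann case}\label{sec:Grassmann}

Equip $H_{s,d}=\Hom_\C(\C^s,\C^d)$ with the Hilbert--Schmidt norm.
For $z\in\C^s$, let $\alpha_z$ be the pull-back of the Euclidean volume form of $\C^d=\R^{2d}$
by $\xi\mapsto\xi z$.
We denote by $\EE$ the mean with respect to the Gaussian measure $\pi^{-s}e^{-|z|^2}dz$, and put
$$
\Theta=\EE\,\alpha_z,\qquad \gamma_d(t)=2^{-d}\,t(t+1)\cdots(t+d-1).
$$
The $2d$-form $\Theta$ is invariant under $U(s)\times U(d)$,
so it defines a closed form on $G_s(\C^{s+d})$.
It is a multiple of the top Chern form of the quotient bundle, but we do not need this fact.

\begin{lemma}\label{lem:Gauss}
Let $E$ be a Hermitian vector space,
and let $\Phi:E\to H_{s,d}$ be a complex linear map of operator norm at most one.
Let $V\subset E$ be an isotropic subspace with an orthonormal basis $v_1,\ldots,v_m$.
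Define $A_z:V\to\C^d$ by $A_zv=\Phi(v)z$, and put
$$
\rho=\frac1d\sum_{j=1}^m\Phi(v_j)^*\Phi(v_j),\qquad t=\tr\rho .
$$
Then $t\leq\min\{s,m/d\}$ and $\EE\Jac(A_z)\leq\gamma_d(t)$.
If $d\geq2$ and equality holds in the last inequality,
then $\rho$ is an orthogonal projection and $A_z\,{}^tA_z$ is a scalar for every $z$.
\end{lemma}

\begin{proof}
Since $V$ is isotropic, the $v_j$ are orthonormal for the Hermitian inner product.
Each of the $d$ coordinates of $\Phi(v)z$ is a complex linear function of $v$ of norm at most $|z|$.
Bessel's inequality therefore gives
$$
\tr(A_z\,{}^tA_z)=\sum_j|\Phi(v_j)z|^2=d\,\langle\rho z,z\rangle\leq d\,|z|^2 .
$$
Thus $0\leq\rho\leq1$, and so $t\leq s$. The bound $t\leq m/d$ follows from $|\Phi(v_j)|\leq1$.
The inequality of arithmetic and geometric means for the $2d$ eigenvalues of $A_z\,{}^tA_z$ gives
$$
\Jac(A_z)\leq2^{-d}\langle\rho z,z\rangle^d .
$$
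By Wick's formula and $\tr\rho^k\leq t$, we have
$$
\EE\langle\rho z,z\rangle^d
=\sum_{\sigma\in\mathfrak S_d}\ \prod_{\text{cycles }c\text{ of }\sigma}\tr\rho^{|c|}
\leq\sum_{\sigma\in\mathfrak S_d}t^{\#\{\text{cycles of }\sigma\}}=t(t+1)\cdots(t+d-1).
$$
In the case of equality, $A_z\,{}^tA_z$ is a scalar for almost all $z$, hence for all $z$.
If $d\geq2$, we also get $\tr\rho^2=\tr\rho$, so $\rho$ is a projection.
\end{proof}

Now let $E=H_{2p,2q}$, $W=\Hom_\HH(\HH^p,\HH^q)$ and $d=2q$.
We define a $K$-invariant form of degree $N=4pq$ by
\begin{equation}\label{eq:psi}
\psi_{p,q}=\frac{\Theta^p}{C_{p,q}},\qquad C_{p,q}=\prod_{l=1}^p\gamma_d(2l).
\end{equation}

\begin{proposition}\label{prop:Grassmann}
The form $\psi=\psi_{p,q}$ has the following properties.
\begin{enumerate}
\item $\|\psi^{\times k}\|\leq1$ for every $k\geq1$, and $\psi$ is self-dual.
\item $|\psi(W)|=1$.
\item If $V\subset E$ is Lagrangian and $|\psi(V)|=1$, then $V\in KW$.
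\item There is $\kappa>0$ such that $|(\psi\times\psi)(V)|\leq1-\kappa\,\delta(V,E\oplus0)$
for all Lagrangian subspaces $V\subset E\oplus E$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a complex subspace $F\subset\C^{2p}$, put $E_F=\{\xi\in E\mid\xi(F^\perp)=0\}$.
If $F$ is spanned by $z$, we write $E_z=\{uz^*\mid u\in\C^d\}$ for $E_F$.

(1) Put $\Xi=\Theta^{\times k}$.
We show by induction on $l$ that every isotropic subspace $V\subset E^{\oplus k}$ of dimension $2dkl$ satisfies
\begin{equation}\label{eq:induction}
|\Xi^l(V)|\leq\prod_{j=1}^l\gamma_d(2j)^k .
\end{equation}
The case $l=0$ is trivial, and the case $l=p$ is the first claim.
Apply Lemma \ref{lem:Gauss} to the $k$ projections $E^{\oplus k}\to E$.
We obtain maps $A^i_z$ and numbers $t_i\geq0$ with $\sum t_i=\dim V/d=2kl$.
For independent Gaussian vectors $z_1,\ldots,z_k$, put $A=(A^1_{z_1},\ldots,A^k_{z_k})$.
By (\ref{eq:Jac}),
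\begin{equation}\label{eq:step}
|\Xi^l(V)|\leq\EE\big[\Jac(A)\,|\Xi^{l-1}(\ker A)|\big].
\end{equation}
When $\Jac(A)\neq0$, the induction hypothesis applies to $\ker A$.
The determinant of a positive semi-definite block matrix
is at most the product of the determinants of its diagonal blocks.
Hence $\Jac(A)\leq\prod_i\Jac(A^i_{z_i})$, and
$$
\EE\Jac(A)\leq\prod_{i=1}^k\gamma_d(t_i)\leq\gamma_d(2l)^k .
$$
Here we used $\prod_i(t_i+j)\leq(2l+j)^k$ for $0\leq j<d$. This proves (\ref{eq:induction}).

If $z_1,\ldots,z_p$ span a complex $p$-plane $F$,
then $\alpha_{z_1}\wedge\cdots\wedge\alpha_{z_p}=\det(\langle z_i,z_j\rangle)^d\,\nu_{E_F}$.
So $\psi$ is a constant multiple of the invariant mean of $\nu_{E_F}$ over $F\in G_p(\C^{2p})$.
Since $*\nu_{E_F}=\nu_{E_{F^\perp}}$, we have $*\psi=\psi$.
Complex conjugation maps $E_F$ to $E_{\bar F}$,
and it preserves the orientation because $\dim_\C E_F=2pq$ is even.
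Hence it preserves $\psi$, and $\psi$ is self-dual.

(2) The value of $\alpha_{z_1}\wedge\cdots\wedge\alpha_{z_p}$ on $W$
is the determinant of $w\mapsto(wz_1,\ldots,wz_p)$.
It is non-zero exactly when $z_1,\ldots,z_p$ is a basis of $\HH^p$.
Its sign is then constant, because $GL(p,\HH)$ is connected.
So $|\Theta^p(W)|$ is the mean of its absolute value, which we compute by (\ref{eq:Jac}).

For a quaternionic subspace $F\subset\HH^p$ of dimension $l$, put $W_F=W\cap E_F$.
Let $z'\neq0$ be the component of $z$ in $F$.
Take a quaternionic orthonormal basis $f_1=z'/|z'|,f_2,\ldots,f_l$ of $F$.
For $w\in W_F$ we have $|w|^2=2\sum_j|wf_j|^2$ and $wz=|z'|\,wf_1$.
Thus on $W_F$
$$
\EE\Jac(A_z)=2^{-d}\,\EE|z'|^{2d}=\gamma_d(2l),
$$
and $\ker A_z=W_{F'}$, where $F'$ is spanned by $f_2,\ldots,f_l$.
Applying this for $l=p,\ldots,1$, we get $|\Theta^p(W)|=C_{p,q}$.

(3) All the inequalities in the proof of (1) for $k=1$ must be equalities.
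Thus equality holds in Lemma \ref{lem:Gauss} for $V$,
and, if $p\geq2$, also for $V_z=\ker A_z$ for almost every $z$.
Let $\tau$ be the reflection in $V$. It is an anti-unitary involution of $E$.
For $|z|=1$ we have
$$
|{}^tA_zu|^2=\tfrac12\big(|u|^2+\mathrm{Re}\langle\tau(uz^*),uz^*\rangle\big).
$$
The last term changes its sign when $u$ is multiplied by $\sqrt{-1}$.
Since $A_z\,{}^tA_z$ is a scalar, this term vanishes.
By polarization $\tau E_z\perp E_z$,
and the complex span of $V_z$ is $(E_z\oplus\tau E_z)^\perp$.

For almost every $z$, the operator $\rho$ of $V_z$ is a projection of rank $2p-2$;
this is trivial if $p=1$.
All elements of $V_z$ vanish on the complex $2$-plane $F=\ker\rho$.
Comparing dimensions, we get $E_z\oplus\tau E_z=E_F$.
Hence $\tau E_z=E_{z'}$ for some $z'\perp z$.
By continuity this holds for all $z\neq0$.

Write $E=\C^d\otimes Y$, where $Y$ is the dual of $\C^{2p}$.
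We have shown that $\tau$ maps each $\C^d\otimes y$ onto some $\C^d\otimes y'$ with $y'\perp y$.
For an orthonormal basis $(y_a)$ of $Y$, we can write $\tau(u\otimes y_a)=B_au\otimes y_a'$
with $(y'_a)$ orthonormal and $B_a$ anti-unitary.
Considering $y=y_1+y_a$, we see that $B_a$ is a multiple of $B_1$.
Therefore $\tau=B_1\otimes B$, where $B$ is anti-unitary and $By\perp y$ for all $y$.
The last condition says that the unitary matrix of $B$ is skew-symmetric, so $B^2=-1$.
Then $B_1^2=-1$, because $\tau^2=1$.
By (2), the reflection in $W$ has the same form.
Any two anti-unitary maps with square $-1$ are unitarily conjugate, and so $V\in KW$.

(4) We refine the step $k=2$, $l=p$ of (\ref{eq:step}).
For unit vectors $z_1,z_2$ we have $2A\,{}^tA=1+B$,
where $B$ is the compression to $E_{z_1}\oplus E_{z_2}$ of the reflection in $V$.
Since $B$ anticommutes with $J$, its eigenvalues are $\pm\mu_1,\ldots,\pm\mu_{2d}$ with $0\leq\mu_j\leq1$. Thus
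$$
2^{2d}\Jac(A)=\prod_j(1-\mu_j^2)^{1/2}\leq1-\tfrac12\max_j\mu_j^2\leq1-\frac{\tr B^2}{8d}.
$$
Each off-diagonal block of the reflection has squared Hilbert--Schmidt norm $4\delta$,
where $\delta=\delta(V,E\oplus0)$.
The mean of the orthogonal projection onto $E_z$ is the scalar $1/(2p)$.
Hence the mean of $\tr B^2$ is at least $2\cdot4\delta/(2p)^2$.
Integrating also over $|z_1|$ and $|z_2|$, we get
$$
\EE\Jac(A)\leq\gamma_d(2p)^2\Big(1-\frac{\delta}{4dp^2}\Big).
$$
Now (4) follows from (\ref{eq:step}) and (\ref{eq:induction}).
\end{proof}

\subsection{Rank one case}\label{sec:rank one}

Let $L$ be a real form of rank one. Put
$$
\cC=\{S_{kW}\mid k\in K\}=\{k\,{}^tk\mid k\in K\}=\exp(\sqrt{-1}\cJ).
$$
This is the set of all unitary matrices in $\cJ^\C$.
Indeed, $\cJ$ contains the product of any two of its elements which commute, so $\cC\subset\cJ^\C$.
Conversely, if $X+\sqrt{-1}Y\in\cJ^\C$ is unitary, then $X$ and $Y$ commute.
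Their joint spectral projections lie in $\cJ$, and therefore $X+\sqrt{-1}Y\in\cC$.

We give $\cC$ the $K$-invariant probability measure.
It is invariant under the multiplication by unit scalars.
For a complex symmetric matrix $S$, set
$$
f(S)=\int_\cC|\det(1+\bar TS)|\,dT=\int_\cC|\det(S-T)|\,dT .
$$

\begin{proposition}\label{prop:Moebius}
Every symmetric matrix $S$ of operator norm at most one satisfies $f(S)\leq f(1)$.
For unitary $S$, equality holds if and only if $S\in\cC$.
\end{proposition}

\begin{proof}
By Takagi's factorization, $S=u\,\mathrm{diag}(s_1,\ldots,s_N)\,{}^tu$ with $u\in U(N)$ and $0\leq s_j\leq1$.
The function $f$ is convex in each $s_j\in[-1,1]$,
so its value does not decrease when we replace the $s_j$ by suitable signs.
Moreover $f$ is $K$-invariant, hence constant on $\cC$.
It remains to show that a maximum point $S$ of $f$ on the symmetric unitary matrices lies in $\cC$.

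We average over classical M\"obius transformations (cf.\ \cite{Hua}).
For $|t|<1$ and $R\in\cC$, put
$$
m_R(S)=(S+tR)(1+t\bar RS)^{-1}.
$$
Then $m_{k\cdot R}(k\cdot S)=k\cdot m_R(S)$ for $k\in K$.
The map $m_1$ applies a diffeomorphism of the unit circle to the eigenvalues of $S$,
and its inverse is obtained by changing the sign of $t$.
Hence each $m_R$ preserves the symmetric unitary matrices and restricts to a diffeomorphism of $\cC$.
From $m_1(S)-m_1(T)=(1-t^2)(1+tS)^{-1}(S-T)(1+tT)^{-1}$ and equivariance, we get
$$
|\det(m_R(S)-m_R(T))|=\frac{(1-t^2)^N\,|\det(S-T)|}{|\det(1+t\bar RS)|\;|\det(1+t\bar RT)|}.
$$
We substitute $m_R(T)$ for $T$ in the integral defining $f(m_R(S))$. This gives
$$
f(m_R(S))\,|\det(1+t\bar RS)|=\int_\cC|\det(S-T)|\,h_t(R,T)\,dT,
$$
where $h_t$ is a $K$-invariant function on $\cC\times\cC$ which does not depend on $S$.
Since $K$ is transitive on $\cC$, the integral $a(t)=\int_\cC h_t(R,T)\,dR$ does not depend on $T$.
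Therefore every symmetric unitary $S$ satisfies
\begin{equation}\label{eq:mean value}
\int_\cC f(m_R(S))\,|\det(1+t\bar RS)|\,dR=a(t)f(S).
\end{equation}

Put $D_t(S)=\int_\cC|\det(1+t\bar RS)|\,dR$.
Taking $S=1$ in (\ref{eq:mean value}), we find $a(t)=D_t(1)$.
Taking a maximum point $S$, we find $D_t(S)\geq D_t(1)$.
Now we expand in $t$. For any matrix $X$,
$$
|\det(1+tX)|=1+t\,\mathrm{Re}\tr X+\frac{t^2}2\big((\mathrm{Re}\tr X)^2-\mathrm{Re}\tr X^2\big)+O(t^3).
$$
We use the invariance under unit scalars,
and then Schur's orthogonality relation for the irreducible representation $\cJ^\C$. This gives
$$
D_t(S)=1+\frac{t^2}4\int_\cC|\tr\bar RS|^2dR+O(t^3)
=1+\frac{N\,|S'|^2}{4\dim\cJ}\,t^2+O(t^3),
$$
where $S'$ is the orthogonal projection of $S$ to $\cJ^\C$
and $|\cdot|$ is the Hilbert--Schmidt norm.
Hence $|S'|^2\geq N=|S|^2$.
So $S$ is a unitary matrix in $\cJ^\C$, that is, $S\in\cC$.
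\end{proof}

For an arbitrary real form $L$ and a Lagrangian subspace $V\subset T_oM$, define
$$
\sigma_L(V)=\int_K|\nu_{kW}(V)|\,dk,
$$
where all Haar measures have total mass one.
We extend $\sigma_L$ to all points of $M$ by $G$-invariance.
If $L$ has rank one, Lemma \ref{lem:reduction} with $N_1=0$ gives $\sigma_L(V)=2^{-N}f(S_V)$.

\begin{lemma}\label{lem:sigma}
If $L$ is a product of real forms of rank one,
then $\sigma_L(V)\leq\sigma_L(W)$ for all Lagrangian subspaces $V$.
\end{lemma}

\begin{proof}
We use induction on the number of factors.
Write $L=L_1\times L_2$, where $L_2$ has rank one and $L_1$ may be a point.
Apply Lemma \ref{lem:reduction} with $\beta=\nu_{k_1W_1}$ and $T=k_2W_2$.
Integrating over $k_1$ and then over $k_2$, we get
$$
\sigma_L(V)\leq\sigma_{L_1}(W_1)\,2^{-N_2}f(S_{22}).
$$
The matrix $S_{22}$ is symmetric and has operator norm at most one.
By Proposition \ref{prop:Moebius}, the right-hand side is at most
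$\sigma_{L_1}(W_1)\sigma_{L_2}(W_2)=\sigma_L(W)$.
\end{proof}

\begin{theorem}\label{thm:rank one}
A product $L$ of real forms of rank one is Hamiltonian volume minimizing.
\end{theorem}

\begin{proof}
We follow the scheme of Kleiner and Oh, which uses three known results.

First, let $L'$ be a closed Lagrangian submanifold.
It is transversal to $gL$ for almost all $g\in G$,
and the Poincar\'e formula of Howard \cite{Howard} (see also \cite[Section 2]{IOS}) states that
\begin{equation}\label{eq:Poincare}
\int_G\#(L'\cap gL)\,dg=c\int_{L'}\sigma_L(T_xL')\,dx
\end{equation}
with $c>0$ independent of $L'$.
Indeed, Howard's integrand at $V=T_xL'$ is the mean over $K$ of
$|V^\perp\wedge kW^\perp|=|V\wedge kW|=|\nu_{JkW}(V)|$, and $J$ belongs to $K$.

Second, $\#(L\cap gL)=SB(L;\Z_2)$ whenever the intersection is transversal
(\cite[Corollary 1.6]{TT1}, \cite[Corollary 1.2]{IIOST}).

Third, $\#(L\cap\phi L)\geq SB(L;\Z_2)$ for a Hamiltonian diffeomorphism $\phi$
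whenever the intersection is transversal.
For K\"ahler--Einstein $M$ this is due to Oh \cite{Oh95}.
For the fixed point set of an anti-symplectic involution of any closed symplectic manifold,
and hence for arbitrary scales of the factors, it is \cite[Theorem A]{BSWX}.

Since $G$ consists of Hamiltonian diffeomorphisms, these results and Lemma \ref{lem:sigma} give
$$
c\,\sigma_L(W)\vol(L)=SB(L;\Z_2)\leq\int_G\#(\phi L\cap gL)\,dg\leq c\,\sigma_L(W)\vol(\phi L).
$$
Hence $\vol(L)\leq\vol(\phi L)$.
\end{proof}

For $S^{2m}$ and $\OO P^2$ the same inequality produces a Lagrangian calibration.

\begin{proposition}\label{prop:Cayley}
Let $L$ be $S^{2m}$ or $\OO P^2$. Orient $W$, and put
$$
\psi=\frac1{\sigma_L(W)}\int_K\nu_{kW}\,dk .
$$
Then $\psi(W)=1$ and $\|\psi\|=1$.
A Lagrangian subspace $V$ with $|\psi(V)|=1$ belongs to $KW$.
Moreover $\|\beta\times\psi\|\leq\|\beta\|$
for every form $\beta$ of middle degree on a Hermitian vector space.
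\end{proposition}

\begin{proof}
Write $k=\exp(\sqrt{-1}X)k_0$ as in (\ref{eq:Cartan}). Then $\nu_{kW}(W)=\det\cos X$.
All eigenvalues of $X\in\cJ$ have even multiplicity, so this number is non-negative.
Hence $\psi(W)=1$.
Since $|\psi(V)|\leq f(S_V)/f(1)$, the next two claims follow from Proposition \ref{prop:Moebius}.
Finally, Lemma \ref{lem:reduction} gives
$|(\beta\times\psi)(V)|\leq\|\beta\|\,f(S_{22})/f(1)\leq\|\beta\|$.
\end{proof}

\subsection{General case}\label{sec:general}

We can now prove the main theorem.

\begin{theorem}\label{thm:main}
For an orientable real form $L$ of a Hermitian symmetric space $M$ of compact type,
the following conditions are equivalent.
\begin{enumerate}
\item $\chi(L)=SB(L;\Z_2)$.
\item $L$ is calibrated by a $G$-invariant Lagrangian calibration.
\item $\vol(L')\geq\vol(L)$ for every Lagrangian cycle $L'$ with $[L']=[L]$ in $H_N(M;\R)$.
\end{enumerate}
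If they hold and $M$ is irreducible,
then equality holds in {\rm(3)} only when $L'$ is congruent to $L$.
\end{theorem}

\begin{proof}
We first show that (1) implies (2).
Consider a diagonal factor, with tangent space $\C^n\oplus\overline{\C^n}$,
and put $\psi=2^n\nu_{\C^n\oplus0}$.
This form is $K$-invariant, and its absolute value on the diagonal is one.
Let $\Phi$ be the projection to $\C^n=H_{1,n}$.
For a Lagrangian subspace $V$, Lemma \ref{lem:Gauss} gives
$n!\Jac(\Phi|_V)\leq\gamma_n(1)=2^{-n}n!$. So $\|\psi\|\leq1$.
The powers $\psi^{\times k}$ are forms of the same kind, with $kn$ in place of $n$.
The exchange of the two summands shows that $\psi$ is self-dual.

Now take the product of these forms over the diagonal factors of $L$
and of the forms (\ref{eq:psi}) over the factors $G_p(\HH^{p+q})$.
By Proposition \ref{prop:Grassmann} (1) and Corollary \ref{cor:doubling},
this product $\beta$ satisfies $\|\beta\|\leq1$.
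By Proposition \ref{prop:Cayley}, the bound persists
when we multiply by the forms of the factors $S^{2m}$ and $\OO P^2$, one at a time.
The resulting form is $K$-invariant and has absolute value one on $W$.
Thus (2) holds.

By (\ref{eq:Stokes}), (2) implies (3).

Next, suppose that (1) holds, that $M$ is irreducible, and that $\vol(L')=\vol(L)$ in (3).
Then $L$ is one of (\ref{eq:even}),
and the calibration has absolute value one on every tangent space of $L'$.
By Propositions \ref{prop:Grassmann} (3) and \ref{prop:Cayley},
these tangent spaces belong to the $G$-orbit of $W$.
By Lemma \ref{lem:rigid}, each component of $L'$ covers a real form congruent to $L$.
Since the volumes agree, there is only one component and it has one sheet.

Finally, we assume that (1) fails and show that (3) fails.
The Poincar\'e dual of a Lagrangian cycle is a primitive class.
All cohomology classes of $M$ have type $(k,k)$.
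So, by the Hodge--Riemann relations,
the intersection form is definite on the primitive part of $H^N(M;\R)$,
which is zero if $N$ is odd.
The self-intersection number of $L$ is $\chi(L)$, up to a sign depending only on $N$.

If $\chi(L)=0$, it follows that $[L]=0$.
A small Lagrangian torus in a Darboux ball then violates (3).

If $\chi(L)\neq0$, all factors of $L$ are orientable and have non-zero Euler number.
So some factor $L_1\subset M_1$ appears in (\ref{eq:not even}).
Let $L_1'\subset M_1$ be the corresponding member of (\ref{eq:even}).
We claim that $[L_1]$ and $[L_1']$ are proportional.
For $Q_{2m}(\C)$ and $E_6/T\cdot Spin(10)$ the primitive middle cohomology is one-dimensional,
since $(b_{2m-2},b_{2m})=(1,2)$ and $(b_{14},b_{16})=(2,3)$ respectively.
For $M_1=G_{2p}(\C^{2p+2q})$, the real cohomology ring is generated by the Chern classes
of the tautological bundles $\mathcal S$ and $\mathcal Q$,
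with the relation $c(\mathcal S)c(\mathcal Q)=1$.
Over $L_1$ and $L_1'$ these bundles are isomorphic to their conjugates,
so their odd real Chern classes vanish there.
The quotient of the ring by the odd Chern classes
is $H^*(G_p(\C^{p+q});\R)$ with doubled degrees.
It is one-dimensional in degree $4pq$, and the claim follows.

Since $\chi(L_1)=\chi(L_1')\neq0$, we get $[L_1]=\pm[L_1']$.
The real forms $L_1$ and $L_1'$ are not congruent.
By what we have already proved, $\vol(L_1')<\vol(L_1)$.
Replacing the factor $L_1$ of $L$ by $L_1'$, suitably oriented,
we obtain a Lagrangian cycle which violates (3).
\end{proof}

\subsection{Quaternionic flag manifolds}\label{sec:flag}

Let $n=n_1+\cdots+n_{r+1}$ with $n_a\geq1$.
The complex flag manifold $M=F_{2n_1,\ldots,2n_r}(\C^{2n})$ consists of the flags
$x_1\subset\cdots\subset x_r$ in $\C^{2n}=\HH^n$ with $\dim_\C x_a=2(n_1+\cdots+n_a)$.
The flags of quaternionic subspaces form the real form $L=F_{n_1,\ldots,n_r}(\HH^n)$,
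which is an orbit of $Sp(n)$.
Let $\pi_a$ be the map to a Grassmann manifold which sends a flag to $x_a$.
The $SU(2n)$-invariant K\"ahler forms of $M$ are
$$
\omega_\lambda=\sum_{a=1}^r\lambda_a\,\pi_a^*\omega_a\qquad(\lambda_1,\ldots,\lambda_r>0),
$$
where $\omega_a$ is the K\"ahler form of the Hilbert--Schmidt metric on the $a$-th Grassmann manifold.

\begin{theorem}\label{thm:flag}
There is $\varepsilon>0$, depending only on $n_1,\ldots,n_{r+1}$,
such that $L$ is calibrated by a Lagrangian calibration of $(M,\omega_\lambda)$
in each of the following cases.
\begin{enumerate}
\item $\lambda_{a+1}\leq\varepsilon\lambda_a$ for $1\leq a<r$.
\item $r=2$, $n_1=1$, and $\lambda_1,\lambda_2$ are arbitrary.
\end{enumerate}
Then $L$ has the least volume among the Lagrangian cycles in its real homology class,
and it is Hamiltonian volume minimizing.
\end{theorem}

\begin{proof}
The form $(\pi_1^*\Theta)^{n_1}\wedge\cdots\wedge(\pi_r^*\Theta)^{n_r}$ is closed and $SU(2n)$-invariant.
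We show that a multiple of it is the required calibration.
It suffices to work at one point of $L$.

Write $\C^{2n}=U_1\oplus\cdots\oplus U_{r+1}$ orthogonally, with $x_a=U_1\oplus\cdots\oplus U_a$.
A tangent vector is a family of maps $\xi_{ab}\in\Hom_\C(U_a,U_b)$ for $a<b$.
Its squared length is $\sum\lambda_{ab}|\xi_{ab}|^2$,
where $\lambda_{ab}=\lambda_a+\cdots+\lambda_{b-1}$.
In the coordinates $\eta_{ab}=\lambda_{ab}^{1/2}\xi_{ab}$,
the tangent space is the orthogonal sum $E_1\oplus\cdots\oplus E_r$, where
$$
E_a=\{(\eta_{ab})_{b>a}\}=H_{2n_a,2q_a},\qquad q_a=n_{a+1}+\cdots+n_{r+1}.
$$
The tangent space $W$ of $L$ is the sum of the subspaces of quaternionic linear maps in the $E_a$.
Put $N_a=\dim_\C E_a=4n_aq_a$.

Let $\Phi_a$ be $d\pi_a$ followed by the multiplication by $\lambda_{ab}^{1/2}$ on each $U_b$ with $b>a$.
For $z=z_1+\cdots+z_a\in x_a$ with $z_c\in U_c$, we have
\begin{equation}\label{eq:Phi}
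\Phi_a(\eta)z=\Big(\eta_{ab}z_a+\sum_{c<a}(\lambda_{ab}/\lambda_{cb})^{1/2}\,\eta_{cb}z_c\Big)_{b>a}.
\end{equation}
Since $\lambda_{ab}<\lambda_{cb}$, the map $\Phi_a$ has operator norm at most one.
The form $\Phi_a^*\Theta$ is a constant multiple of $\pi_a^*\Theta$. Put
$$
\psi=\bigwedge_{a=1}^r\frac{(\Phi_a^*\Theta)^{n_a}}{C_{n_a,q_a}},\qquad
\psi_0=\psi_{n_1,q_1}\times\cdots\times\psi_{n_r,q_r}.
$$

We decompose forms according to their degrees $(m_1,\ldots,m_r)$ in $E_1,\ldots,E_r$.
By (\ref{eq:Phi}), a change of sign on $E_c$ is compensated by a change of sign of $z_c$.
So only even degrees occur in $\Phi_a^*\Theta$.
This form is the sum of the form $\Theta$ of $E_a$
and of components on $E_1\oplus\cdots\oplus E_a$ which have positive degree in some $E_c$ with $c<a$.
Hence each component of $\psi-\psi_0$ satisfies $\sum m_a=\sum N_a$ and $\sum am_a<\sum aN_a$.
Therefore it has $m_a\geq N_a+2$ for some $a$.

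For a Lagrangian subspace $V$, put $\delta(V)=\max_a\delta(V,E_a)$.
We evaluate such a component on the basis (\ref{eq:basis}) of $V$
for the splitting $E_a\oplus E_a^\perp$.
Each term contains at least $N_a+2$ of the factors $c_j$.
By (\ref{eq:JP}) the spectrum of $P$ is symmetric about $1/2$,
so at most $N_a$ of the $c_j^2$ exceed $1/2$.
Thus each term contains two factors with $c_i^2,c_j^2\leq1/2$.
They satisfy $c_ic_j\leq c_i^2s_i^2+c_j^2s_j^2\leq\delta(V)$. Consequently
\begin{equation}\label{eq:error}
|(\psi-\psi_0)(V)|\leq C\,|\psi-\psi_0|\,\delta(V),
\end{equation}
where $|\psi-\psi_0|$ is the Euclidean norm and $C$ depends only on the dimensions.
Since $\delta(W)=0$, Proposition \ref{prop:Grassmann} (2) gives $|\psi(W)|=|\psi_0(W)|=1$.
It remains to show that $\|\psi\|\leq1$.

(1) Apply Lemma \ref{lem:doubling} to $\psi_0$ and the splitting $E_a\oplus E_a^\perp$,
where $\delta(V,E_a)=\delta(V)$.
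We bound the first factor by Proposition \ref{prop:Grassmann} (4),
and the second by Corollary \ref{cor:doubling}.
This gives
$$
|\psi_0(V)|\leq1-\kappa'\delta(V),
$$
with $\kappa'>0$ depending only on $n_1,\ldots,n_{r+1}$.
If $\varepsilon\leq1$, the ratios $\lambda_{ab}/\lambda_{cb}$ in (\ref{eq:Phi}) are at most $r\varepsilon$.
So $C|\psi-\psi_0|\leq\kappa'$ when $\varepsilon$ is small enough.
Then (\ref{eq:error}) gives $|\psi(V)|\leq1$.

(2) In this case $\psi$ is a multiple of $\Phi_1^*\Theta\wedge(\Phi_2^*\Theta)^{n_2}$.
We apply (\ref{eq:Jac}) and Lemma \ref{lem:Gauss} to the factors in turn, as in (\ref{eq:step}).
For $\Phi_1$ we have $t\leq s=2$, so the mean Jacobian is at most $\gamma_{2q_1}(2)=C_{1,q_1}$.
The remaining steps apply $\Phi_2$ to isotropic subspaces of dimension $4q_2l$, for $l=n_2,\ldots,1$.
There $t\leq2l$, so the mean Jacobian is at most $\gamma_{2q_2}(2l)$.
The product of all these bounds is $C_{1,q_1}C_{n_2,q_2}$, and hence $|\psi(V)|\leq1$.

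The last assertion follows from (\ref{eq:Stokes}).
\end{proof}

\section{Examples}\label{sec:examples}

In this section we evaluate the forms and integrals of Section \ref{sec:volume} in two simple cases.

\subsection{The case $M=G_2(\C^{2q+2})$}

Here $d=2q$ and $\psi_{1,q}=2^d\,\Theta/(d+1)!$.
On a complex subspace $E_z$ the form $\Theta$ takes the value $\EE|z_1|^{2d}=d!$,
where $z_1$ is one Gaussian coordinate. Hence
$$
\psi_{1,q}(E_z)=\frac{4^q}{2q+1}>1 .
$$
So $\psi_{1,q}$ is not a calibration in the usual sense,
and the Lagrangian condition cannot be dropped from Proposition \ref{prop:Grassmann}.

On the subspace of real matrices, $\alpha_z$ takes the value $\pm(\mathrm{Im}\,\bar z_1z_2)^d$,
with a sign independent of $z=(z_1,z_2)$.
The variable $2\,\mathrm{Im}(\bar z_1z_2)/|z|^2$ is uniformly distributed on $[-1,1]$
and independent of $|z|$.
Thus $\psi_{1,q}$ has absolute value $1/(2q+1)$ on the tangent spaces of $G_2(\R^{2q+2})$.
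By the proof of Theorem \ref{thm:main}, this real form is homologous to $\pm\HH P^q$. Therefore
$$
\vol\big(G_2(\R^{2q+2})\big)=(2q+1)\vol(\HH P^q).
$$

\subsection{The case $M=S^2(r_1)\times\cdots\times S^2(r_n)$}

Let $L$ be the product of the equators of round spheres of radii $r_1,\ldots,r_n$.
For each factor we have $\cC=U(1)$ and $f(1)=4/\pi$.
So Lemma \ref{lem:sigma} reads $\sigma_L(V)\leq(2/\pi)^n$.
For $n=2$ this is the upper bound in the Poincar\'e formula of \cite{IOS}.
By Theorem \ref{thm:rank one}, for all $n$ and every Hamiltonian diffeomorphism $\phi$ of $M$,
$$
\vol(\phi L)\geq(2\pi)^nr_1\cdots r_n .
$$

\end{document}
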